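\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ass}{Assumption}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{prob}{Problem}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\SL}{SL}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}\par\nopagebreak}

\title[Divergent directions]{Divergent directions of Teichm\"uller geodesic flow on non-lattice surfaces}
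\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Unless a quadratic differential is a lattice surface, the directions in which its Teichm\"uller geodesic diverges in the stratum form a set of Hausdorff dimension one-half. This remains true when the divergence is required to be slower than any prescribed rate.
\end{abstract}

\maketitle

\section{Introduction}

A forward orbit of a flow on a locally compact space is \emph{divergent} if it has no accumulation point. It is \emph{divergent on average} if its visits to each compact set occupy a set of times of density zero. The first property implies the second.

Let $q$ be a unit-area quadratic differential on a Riemann surface of genus $g$ with $n$ punctures. Its \emph{singular set} consists of the zeros and the punctures, and is assumed to be nonempty. The differential belongs to a stratum of the moduli space $Q_{g,n}$ of quadratic differentials. The group $\SL(2,\R)$ acts on this stratum, and it contains the Teichm\"uller geodesic flow $g_t$ and the rotations $r_\theta$. Let $D(q)$ be the set of $\theta$ for which $g_tr_\theta q$ diverges in the stratum. Equivalently, the length $\sys(g_tr_\theta q)$ of the shortest saddle connection tends to zero. Let $DA(q)$ be the set of $\theta$ for which the geodesic diverges on average in the stratum. We call $q$ a \emph{lattice surface} if its stabilizer in $\SL(2,\R)$ is a lattice.

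Apisa and Masur~\cite{AM} proved that $DA(q)$ has Hausdorff dimension $\frac12$ for every $q$, the upper bound being due to~\cite{AAEKMU}. They observe that the smaller set $D(q)$ cannot be substituted for $DA(q)$, because it is countable on lattice surfaces. We show that there are no other exceptions.

\begin{theorem}\label{T1}
Let $q$ be a quadratic or Abelian differential. If $q$ is a lattice surface, then $D(q)$ is countable. If it is not, then $D(q)$ has Hausdorff dimension $\frac12$.
\end{theorem}

The lower bound holds in a stronger form.

\begin{theorem}\label{T2}
Suppose that $q$ is not a lattice surface, and let $\rho:[0,\infty)\to(0,\infty)$ be any function tending to zero. The set of $\theta\in D(q)$ such that
\[ \sys(g_tr_\theta q)\ge\rho(t)\quad\text{for all large }t \]
has infinite $\frac12$-dimensional Hausdorff measure.
\end{theorem}

\begin{coro}\label{C1}
On every non-lattice surface, the divergent directions whose foliation is uniquely ergodic form a set of Hausdorff dimension $\frac12$.
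\end{coro}

\begin{rem}
The theorems concern divergence in the stratum. When the stratum is closed in $Q_{g,n}$, this is the same as divergence in $Q_{g,n}$. That covers the strata $\cH(2g-2)$ and $\mathcal Q(4g-4)$, and every stratum in which all the zeros are at punctures.

In general Theorem~\ref{T1} is false for divergence in $Q_{g,n}$. Take a lattice surface of genus $g\ge2$ and puncture it at a point whose orbit under the affine group is infinite. The result is not a lattice surface. But the forgetful map $\mathcal M_{g,1}\to\mathcal M_g$ is proper, so only countably many directions diverge in $Q_{g,1}$. Compare the examples of Smillie--Weiss~\cite{SW08}.
\end{rem}

\subsection*{Connection with Previous Results}

Write $\mathrm{NUE}(q)$ for the set of directions whose foliation is not uniquely ergodic. Masur's criterion~\cite{M92} gives
\[ \mathrm{NUE}(q)\subseteq D(q)\subseteq DA(q). \]
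Masur~\cite{M91} proved that the dimension of $D(q)$ is equal to a positive constant for almost every $q$ in a stratum. Theorem~\ref{T1} shows that this constant is $\frac12$.

The value $\frac12$ was previously obtained for typical surfaces in certain strata, and for special families. The set $\mathrm{NUE}(q)$ has dimension $\frac12$ for almost every surface in $\cH(2)$ by Athreya--Chaika~\cite{AC}, in hyperelliptic components by Chaika--Masur~\cite{CM}, and in further components of $\cH(g-1,g-1)$ by Wei~\cite{W1}. Wei--Yang~\cite{WY} proved the same for every non-lattice surface in the eigenform loci of nonsquare discriminant in $\cH(1,1)$.

The closest precedent for Theorem~\ref{T1} is due to Cheung--Hubert--Masur~\cite[Theorem 1.2]{CHM}, who proved it for a one-parameter family of slit tori. Single geodesics that diverge arbitrarily slowly in the moduli space of Riemann surfaces were constructed by Cheung~\cite{C04} on certain torus covers, and by Wei~\cite{W2} on almost every surface in $\cH(1,1)$.

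Like these slit constructions, ours produces a sequence of saddle connections with small consecutive cross products. As in~\cite{C04,W2}, the cross products are held at one scale for a long time before being lowered. As in~\cite{AM}, the exponent $\frac12$ comes from the divergence of the harmonic series. Section~\ref{S:rigid} adapts arguments of Vorobets~\cite{V96} and Smillie--Weiss~\cite{SW10}. The new task is to run the construction on an arbitrary surface, with no explicit model and no Diophantine condition.

Our short saddle connections may join distinct zeros, so they need not produce short curves. For this reason we have not been able to settle the following question. Nor do we address the corresponding question for $\mathrm{NUE}(q)$ asked in~\cite{AM}.

\begin{prob}
Is the set of directions that diverge in $Q_{g,n}$ always either countable or of Hausdorff dimension $\frac12$?
\end{prob}

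\section{Cylinders and the Horocycle Flow}\label{S:horo}

Every $q$ has a finite cover, branched only over its singular set, on which it becomes the square of an Abelian differential that vanishes at every preimage of a singular point. Indeed, take the holonomy double cover and then a normal cover ramified over all these preimages. Saddle connections lift and project to saddle connections, so $\sys$ changes by a constant factor. The stabilizers are commensurable by Gutkin--Judge~\cite{GJ}. We may therefore make the following assumption.

\begin{ass}
All surfaces belong to a fixed stratum $\cH$ of unit-area Abelian differentials of genus at least two, with set of zeros $\Sigma$.
\end{ass}

Set $G=\SL(2,\R)$ and
\[ g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix}. \]
Let $\Hol(y)\subset\R^2$ be the set of holonomy vectors of oriented saddle connections on $y$. The \emph{rise} of a saddle connection or core curve with holonomy $(a,b)$ is $|b|$. We write $v\times v'=\det(v,v')$. Cylinders are open and maximal. A direction is \emph{periodic} if the closures of its cylinders cover the surface. It is \emph{parabolic} if, in addition, the moduli (height over circumference) of these cylinders are commensurable.

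We use the following standard facts; see~\cite{MT}.
\begin{enumerate}
\item The sets $\{\sys\ge\delta\}$ are compact. Each surface has finitely many saddle connections and cylinders of bounded length. The number of disjoint cylinders is bounded on $\cH$.
\item If $y_n\to y$, each saddle connection or cylinder of $y$ persists on $y_n$ for large $n$, and holonomies and areas converge.
\item If $y_n\to y$, saddle connections of bounded length on $y_n$ subconverge to concatenations of parallel saddle connections. Cylinders of bounded circumference and area bounded below subconverge to cylinders, together with their holonomies and areas.
\item If $y$ is horizontally periodic, then $u_s$ acts on the twist parameters by a linear flow on a torus. Hence $u_sy\to y$ along some sequence $s\to\infty$. If the direction is parabolic, the orbit is closed.
\end{enumerate}
We also need three theorems.

\begin{thm}[{Minsky--Weiss~\cite[Theorem 6.3]{MW}}]\label{T:MW}
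There are $C,\gamma,\ell_0>0$, depending only on $\cH$, with the following property. Let $J$ be an interval and $0<\ell\le\ell_0$. Suppose that every saddle connection of $y$ has length at least $\ell$ on $u_sy$ for some $s\in J$. Then for all $\delta>0$,
\[ |\{s\in J:\sys(u_sy)<\delta\}|\le C(\delta/\ell)^\gamma|J|. \]
\end{thm}

\begin{thm}[{Smillie--Weiss~\cite[Theorem 1.3]{SW10}}]\label{T:SW}
A surface $x$ is a lattice surface if and only if the nonzero numbers $|v\times v'|$, for $v,v'\in\Hol(x)$, are bounded away from zero.
\end{thm}

\begin{thm}[{Masur; see Vorobets~\cite[Theorem 1.2]{V03}}]\label{T:L}
There is $L\ge1$ such that every surface in $\cH$ has a cylinder of circumference at most $L$.
\end{thm}

\begin{defn}
For $0<\eps\le1$, let $O_\eps$ be the set of surfaces having a saddle connection with rise in $(0,\eps)$. This set is open and $u_s$-invariant.
\end{defn}

\begin{lemma}\label{L:periodic}
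A surface lies outside $O_\eps$ if and only if it is horizontally periodic and all its horizontal cylinders have height at least $\eps$.
\end{lemma}
\begin{proof}
On a horizontally periodic surface, every non-horizontal saddle connection crosses a horizontal cylinder. Each such cylinder is crossed by a saddle connection whose rise is its height. So it suffices to show that any $y\notin O_\eps$ is horizontally periodic.

If it is not, some horizontal separatrix is infinite. It is dense in a minimal component, so it accumulates at a zero. On the other hand, the rays that leave its initial point at an acute angle to it meet no zero before they have risen or fallen by $\eps$. They sweep out an immersed half-strip of width $2\eps$ around the separatrix, with no zero in its interior. This is a contradiction.
\end{proof}

The next lemma is in the spirit of the linearization method of Dani--Margulis~\cite{DM}. It is important that the same $\eps$ appears in both alternatives.

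\begin{lemma}\label{L:avoid}
Let $K\subset\cH$ be compact, $0<\eps\le1$ and $0<\eta\le\frac14$. There are $c>0$ and a compact set $K'\subset O_\eps$ such that, for every $y\in K$ and $T>0$, one of the following holds.
\begin{enumerate}
\item[(i)] $|\{s\in[0,T]:u_sy\in K'\}|\ge cT$.
\item[(ii)] The surface $y$ has disjoint cylinders $C_i$, of total area greater than $1-\eta$, whose core holonomies $(a_i,b_i)$ satisfy
\[ |a_i+sb_i|\le(1+\eta)\area(C_i)/\eps\quad\text{for all }s\in[0,T]. \]
\end{enumerate}
\end{lemma}
\begin{proof}
Set $c=\eta/100$. By Theorem~\ref{T:MW} there is $\delta>0$ such that, for all $y\in K$ and $T>0$, the surface $u_sy$ lies in $K^+=\{\sys\ge\delta\}$ for all $s\in[0,T]$ outside a set of measure at most $cT$. Call a cylinder $C$ with core holonomy $(a,b)$ \emph{low} if $|b|\le\eps/2$ and $\area(C)\ge\delta\eps/2$. Put $r(C)=\eps|a|/\area(C)$.

\step{Step 1: The set $K^+\setminus O_\eps$ has an open neighborhood $V$ in which every surface has the following properties.}
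\begin{enumerate}
\item[(a)] It has disjoint low cylinders of total area greater than $1-\eta$, each with $r<1+\eta/2$.
\item[(b)] It has no low cylinder with $r\in[1+\eta/2,1+\eta]$.
\end{enumerate}
Let $z\in K^+\setminus O_\eps$. By Lemma~\ref{L:periodic}, its horizontal cylinders fill it, have area at least $\delta\eps$, and have $r\le1$. They persist, so (a) holds near $z$. If (b) failed along a sequence tending to $z$, then $z$ would have a low cylinder with $r>1$. A low cylinder on $z$ is horizontal, since $z\notin O_\eps$. So this is impossible.

\step{Step 2: The lemma holds with $K'=K^+\setminus V$.}
Suppose that (i) fails. Then $E=\{s\in[0,T]:u_sy\notin V\}$ has measure less than $2cT$. By the Hardy--Littlewood maximal inequality, the intervals $J$ with $|E\cap J|\ge\frac\eta8|J|$ cover a set of measure at most $24|E|/\eta<T/2$. Choose $s_0\in[0,T]\setminus E$ lying in none of them.

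Let $C$ be one of the cylinders given by (a) on $u_{s_0}y$. It is low on every $u_sy$, and there $r(C)=|f(s)|$ for an affine function $f$. Suppose that $|f(s_1)|=1+\eta$ for some $s_1\in[0,T]$. On the interval $J$ between $s_0$ and $s_1$, the function $f$ varies by at most $3$. Hence $|f|\in[1+\eta/2,1+\eta]$ on a subinterval of length at least $\frac\eta6|J|$. By (b), this subinterval lies in $E$, contrary to the choice of $s_0$. So $|f|<1+\eta$ on $[0,T]$, which gives (ii).
\end{proof}

Note that (ii) implies $|a_i|\le2/\eps$ and $|b_i|\le4/(\eps T)$.

\begin{cor}\label{C:density}
For every compact $K\subset O_\eps$ there are $c,T_0>0$ and a compact $K'\subset O_\eps$ such that (i) holds for all $y\in K$ and $T\ge T_0$.
\end{cor}
\begin{proof}
It suffices to find $\eta$ and $T_0$ for which (ii) never holds with $y\in K$ and $T\ge T_0$. Otherwise (ii) holds along sequences $\eta_n\to0$, $T_n\to\infty$ and $y_n\to y\in K$. Pass to a subsequence and discard the cylinders whose areas tend to zero. The others converge to disjoint horizontal cylinders on $y$, of total area one and height at least $\eps$. Thus $y\notin O_\eps$, a contradiction.
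\end{proof}

\begin{cor}\label{C:fat}
For each $\eps$ there is a compact set $K_*\subset O_\eps$ with the following property. If $y$ has no horizontal saddle connection shorter than $1$, then either $u_sy\in K_*$ for arbitrarily large $s$, or horizontal cylinders of height at least $\eps/2$ cover more than half of $y$.
\end{cor}
\begin{proof}
The finitely many saddle connections of $y$ that are shorter than $1$ all become long under $u_s$. By Theorem~\ref{T:MW}, the orbit of $y$ meets a compact set $K$ that depends only on $\cH$. Both conclusions are $u_s$-invariant, so we may assume that $y\in K$.

Apply Lemma~\ref{L:avoid} with $\eta=\frac14$ and let $K_*=K'$. If (i) holds for arbitrarily large $T$, we get the first conclusion. Otherwise (ii) holds for all large $T$. There are only finitely many candidates for the cylinders $C_i$, so for large $T$ they are horizontal. Their heights are at least $4\eps/5$ and their total area exceeds $\frac34$.
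\end{proof}

\section{The Path Selection Process}\label{S:paths}

For a vector $v=(a,b)$ with $a>0$, define
\[ B_v=\begin{pmatrix}1/a&0\\-b&a\end{pmatrix},\qquad I(v)=\Big[\frac ba-\frac1{a^2},\ \frac ba+\frac1{a^2}\Big]. \]
If $v'=(a',b')$ with $a'>0$, then $w=B_vv'=(a'/a,\,v\times v')$, and
\begin{equation}\label{E:cocycle}
B_{v'}=B_wB_v,\qquad I(v')=\frac ba+\frac1{a^2}I(w).
\end{equation}

\begin{defn}
Let $\cS\subset\cH$ be the set of surfaces with a horizontal saddle connection of length at most $1$. It is closed and $u_s$-invariant. Put $\cS_\eps=\cS\cap O_\eps$.

An \emph{$\eps$-step} from $y\in\cS$ is a vector $v=(a,b)\in\Hol(y)$ with $a>2$ and $0<|b|<\eps$. Its \emph{cost} is $a$ and its \emph{endpoint} is $B_vy$. An \emph{$\eps$-path} is a sequence of $\eps$-steps, possibly empty, each starting at the endpoint of the previous one. The cost of a finite path is the product of the costs of its steps.
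\end{defn}

The endpoint of an $\eps$-step lies in $\cS_\eps$. Indeed, $v$ becomes $(1,0)$, and a horizontal saddle connection $(\ell,0)$ with $\ell\le1$ becomes $(\ell/a,-\ell b)$. A finite path from $y$ persists on all nearby surfaces in $\cS$, and its cost and endpoint vary continuously.

Fix $x\in\cH$ and $v_0=(a_0,b_0)\in\Hol(x)$ with $a_0>0$. By~\eqref{E:cocycle}, an $\eps$-path from $B_{v_0}x$ is the same thing as a sequence $v_n=(a_n,b_n)\in\Hol(x)$ with
\[ a_{n+1}>2a_n,\qquad 0<|v_n\times v_{n+1}|<\eps. \]
The successive endpoints are $B_{v_n}x$, and the cost up to $v_n$ is $a_n/a_0$. We call this a \emph{path from $v_0$}. For $\alpha\in\R$, put
\[ x^\alpha_t=g_{-t}\begin{pmatrix}1&0\\-\alpha&1\end{pmatrix}x. \]

\begin{lemma}\label{L:limit}
Let $(v_n)$ be an infinite $1$-path.
\begin{enumerate}
\item The intervals $I(v_n)$ are nested and shrink to a point $\alpha$.
\item If $v_n\times v_{n+1}\to0$, then $\sys(x_t^\alpha)\to0$.
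\item If $\log a_n\le t\le\log a_m$, then $\sys(x^\alpha_t)\ge\frac{a_n}{2a_m}\sys(B_{v_n}x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
A step $w$ satisfies $I(w)\subset[-\frac34,\frac34]$, so (1) follows from~\eqref{E:cocycle}.

For (2), let $\beta_n=\sup_{j\ge n}|v_j\times v_{j+1}|$. Then
\[ \Big|\alpha-\frac{b_n}{a_n}\Big|\le\sum_{j\ge n}\frac{\beta_n}{a_ja_{j+1}}\le\frac{2\beta_n}{a_na_{n+1}}. \]
On $x_t^\alpha$ the vector $v_n$ becomes $(e^{-t}a_n,\,e^t(b_n-\alpha a_n))$. This has length at most $3\sqrt{\beta_{n-1}}$ whenever
\[ a_n/\sqrt{\beta_{n-1}}\le e^t\le a_{n+1}/\sqrt{\beta_n}. \]
These ranges of $t$ cover a half-line.

For (3), at time $t=\log a_n$ we have $x_t^\alpha=\left(\begin{smallmatrix}1&0\\c&1\end{smallmatrix}\right)B_{v_n}x$, where $c=a_n(b_n-\alpha a_n)$. Since $\alpha\in I(v_n)$, we have $|c|\le1$, so this matrix shrinks lengths by a factor of at most $2$. The remaining flow shrinks them by a factor of at most $a_m/a_n$.
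\end{proof}

\begin{rem}
Three things are needed in order to build many divergent paths. There must be many steps to choose from, which is shown in Section~\ref{S:many}. The endpoints must be brought back to a compact set, so that the estimates stay uniform. This is done in Section~\ref{S:return}. Finally, we must be able to lower $\eps$. The surfaces on which this is impossible are described in Section~\ref{S:rigid}, and Sections~\ref{S:arith} and~\ref{S:escape} show how to avoid them.
\end{rem}

\section{A definite proportion of times produce steps}\label{S:many}

\begin{lemma}\label{L:step}
For every compact $K\subset\cS_\eps$ there are $R>0$ and a compact $K'\subset\cS_\eps$ with the following property. If $s\ge R$ and $u_sy\in K$, then $y$ has an $\eps$-step $v$ with cost at most $2s$, with endpoint in $K'$, and with $I(v)$ contained in the $R/s^2$-neighborhood of $-1/s$.
\end{lemma}
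\begin{proof}
By compactness there is $r\ge1$ such that each surface in $K$ has a saddle connection $(a',b)$ with $|a'|\le r$ and $1/r\le-b\le\eps-1/r$. Put $R=6r^2$. Choose such a saddle connection on $u_sy$. On $y$ it has holonomy $v=(a,b)$, where $a=a'-sb$. Then
\[ 3\le\frac s{2r}\le a\le2s,\qquad\Big|\frac ba+\frac1s\Big|=\frac{|a'|}{as}\le\frac{2r^2}{s^2},\qquad\frac1{a^2}\le\frac{4r^2}{s^2}. \]
This proves the claims about the cost and the interval. The matrix
\[ B_vu_{-s}=\begin{pmatrix}1/a&-s/a\\-b&a'\end{pmatrix} \]
has entries bounded by $2r$. So the endpoints $B_vy$ lie in a compact subset of $\cS$ that depends only on $K$.

Let $\delta=\min_K\sys$. The surface $y$ has a horizontal saddle connection with length in $[\delta,1]$. On $B_vy$, it has bounded length and rise in $[\delta/r,\eps-1/r]$. Hence every limit of endpoints lies in $O_\eps$. Let $K'$ be the closure of the set of endpoints.
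\end{proof}

\begin{prop}\label{P:many}
For every compact $K\subset\cS_\eps$ there are $C\ge1$ and a compact $K'\subset\cS_\eps$ with the following property. Each $y\in K$ has $\eps$-steps $v^1,v^2,\dots$ with endpoints in $K'$, such that $v^i$ costs at most $Ci$ and the intervals $I(v^i)$ are pairwise disjoint.
\end{prop}
\begin{proof}
Corollary~\ref{C:density} gives $c$, $T_0$ and a compact subset of $O_\eps$. Let $K''$ be the intersection of this subset with $\cS$, and let $R$ and $K'$ be given by Lemma~\ref{L:step} for $K''$. Call $s\ge0$ \emph{good} if $u_sy\in K''$.

Put $\Delta=5R$ and $s_0=0$. Let $s_i$ be the first good time that is at least $s_{i-1}+\Delta$. The good times in $[0,s_i]$ have measure at most $i\Delta$, so $s_i\le\max(T_0,i\Delta/c)$. Let $v^i$ be the step that Lemma~\ref{L:step} associates to $s_i$. It costs at most $2s_i$. For $1\le i<j$ we have
\[ \frac1{s_i}-\frac1{s_j}\ge\frac\Delta{2s_i^2}>\frac R{s_i^2}+\frac R{s_j^2}, \]
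so the intervals are disjoint.
\end{proof}

\section{Trapped surfaces are rigid}\label{S:rigid}

Throughout this section, $0<\eps'<\eps\le1$.

\begin{defn}
An \emph{$\eps$-chain} on $y\in\cS$ is a sequence $v_0=(1,0),v_1,\dots,v_k$, with $k\ge1$ and $v_1,\dots,v_k\in\Hol(y)$, such that $0<|v_{i-1}\times v_i|<\eps$ for all $i$. A surface $y\in\cS_\eps$ is \emph{$(\eps,\eps')$-trapped} if every $\eps$-chain on it satisfies $|v_{k-1}\times v_k|\ge\eps'$.
\end{defn}

The set of trapped surfaces is $u_s$-invariant. It has a second invariance property:
\begin{itemize}
\item[($*$)] If $y$ is trapped, $v\in\Hol(y)$ has rise in $(0,\eps)$, and $A\in G$ sends $v$ to $(1,0)$, then $Ay$ is trapped.
\end{itemize}
Indeed, $Ay\in\cS_\eps$ for the same reason as for a step. A chain on $Ay$ pulls back to a sequence starting at $v$, and putting $(1,0)$ in front gives a chain on $y$.

The vectors in a chain need not grow, unlike those in a path. Recurrence lets us convert chains into paths.

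\begin{lemma}\label{L:turn}
If $y\in\cS_\eps$ is not $(\eps,\eps')$-trapped, then some $\eps$-path from $y$ ends in $\cS_{\eps'}$.
\end{lemma}
\begin{proof}
Take a chain with $|v_{k-1}\times v_k|<\eps'$, and use induction on $k$. If $y\in O_{\eps'}$, the empty path works. This covers the case $k=1$.

Otherwise $y$ is horizontally periodic by Lemma~\ref{L:periodic}. So $u_sy\to y$ along a sequence $s\to\infty$, and the chain persists on these surfaces. Applying $u_{-s}$ gives chains $(v_i')$ on $y$ that satisfy the same inequalities. The first coordinate of $v_1'$ tends to infinity in absolute value. For large $s$, one of $\pm v_1'$ is therefore an $\eps$-step. The rest of the chain gives a shorter chain on its endpoint, with the same last cross product.
\end{proof}

\begin{lemma}\label{L:parabolic}
Let $y$ be $(\eps,\eps')$-trapped. Then the horizontal direction is parabolic. The circumferences $w_i$ and heights $h_i$ of its cylinders lie in $[\eps',1/\eps']$, and the ratios of their moduli lie in a finite set depending only on $\eps'$. The direction of every saddle connection with rise in $(0,\eps)$ is also parabolic.
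\end{lemma}
\begin{proof}
Since $y\in O_\eps\setminus O_{\eps'}$, it is horizontally periodic, all $h_i$ are at least $\eps'$, and one of them, say $h_1$, is less than $\eps$. The $j$th cylinder is crossed by saddle connections $\sigma_{j,l}=(t_j+lw_j,h_j)$, for $l\in\Z$.

Each $\sigma_{1,k}$ can be the term $v_1$ of a chain. So no vector of $\Hol(y)$ has cross product with $\sigma_{1,k}$ of absolute value in $(0,\eps')$. Applied to horizontal saddle connections, this gives $w_i\ge\eps'$. The upper bounds follow from $w_ih_i\le1$.

As $k$ and $l$ vary, the numbers $\sigma_{1,k}\times\sigma_{j,l}$ fill a coset of the group $w_1h_j\Z+w_jh_1\Z$. This coset misses $(0,\eps')$, so the group is $d\Z$ for some $d\ge\eps'$. The ratio of moduli $w_1h_j/(w_jh_1)$ is therefore a quotient of positive integers that are at most $(\eps')^{-3}$. The last assertion follows from ($*$).
\end{proof}

The next lemma recalls the construction of Thurston and Veech~\cite{Th,Ve}. Part (2) is due to Hubert--Lanneau~\cite{HL}.

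\begin{lemma}\label{L:TV}
Suppose that the horizontal and vertical directions of $y$ are parabolic, so that the saddle connections in these directions cut $y$ into rectangles.
\begin{enumerate}
\item Up to the action of $g_t$, the surface is determined by the gluing pattern of the rectangles and the ratios of the moduli in each of the two directions.
\item The ratios of the horizontal circumferences lie in a totally real number field.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $w,h$ be the vectors of circumferences and heights of the horizontal cylinders, and let $w',h'$ be those of the vertical cylinders. Let $N_{ij}$ count the rectangles shared by the $i$th horizontal and the $j$th vertical cylinder. Then
\[ w=Nh',\qquad w'=N^Th,\qquad h=\mu Dw,\qquad h'=\mu'D'w'. \]
Here $\mu,\mu'>0$, and $D,D'$ are positive rational diagonal matrices that record the ratios of the moduli.

Thus $w$ is a positive eigenvector of the nonnegative rational matrix $ND'N^TD$, which is irreducible because $y$ is connected. By the Perron--Frobenius theorem, the eigenvalue $\lambda$ is simple and $w$ is unique up to scale. Then $h$ and $h'$ are each determined up to scale, and the area is one. This proves (1).

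The ratios $w_i/w_j$ lie in $\Q(\lambda)$. The matrix is conjugate to the symmetric matrix $D^{1/2}ND'N^TD^{1/2}$, so all Galois conjugates of $\lambda$ are real. This proves (2).
\end{proof}

\begin{prop}\label{P:finite}
There are a finite set $Z\subset\cH$ and $R>0$ such that every $(\eps,\eps')$-trapped surface has the form $u_sg_tz$, with $z\in Z$ and $|s|,|t|\le R$.
\end{prop}
\begin{proof}
Use the notation of Lemma~\ref{L:parabolic}. A shear $u_s$ with $|s|\le(\eps')^{-2}$ makes some $\sigma_{1,k}$ vertical. Apply ($*$) to the matrix $\left(\begin{smallmatrix}0&1/h_1\\-h_1&0\end{smallmatrix}\right)$, and then apply Lemma~\ref{L:parabolic}. We find that the vertical direction is parabolic, that its ratios of moduli lie in a fixed finite set, and that its cylinders have width at least $\eps'/h_1\ge\eps'$.

The rectangles of Lemma~\ref{L:TV} have area at least $(\eps')^2$, so there are finitely many possible gluing patterns. Hence the sheared surface is $g_tz$, with $z$ in a fixed finite set. The bounds on the heights $h_i$ bound $t$.
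\end{proof}

\section{A fixed orbit contains no traps at small scales}\label{S:arith}

Trapped surfaces exist at arbitrarily small scales, since lattice surfaces provide examples. We now show that this cannot happen within a single $G$-orbit, provided that $\eps$ may be enlarged by a fixed factor.

\begin{lemma}\label{L:galois}
For each $x\in\cH$ there is $c_0\in(0,1]$ with the following property. Suppose that $x$ has at least two parabolic directions. If $v$ is the core holonomy of a cylinder in a parabolic direction, and $v'\in\Hol(x)$ is not parallel to $v$, then $|v\times v'|\ge c_0$.
\end{lemma}
\begin{proof}
The cross products of vectors in $\Hol(x)$ generate a finitely generated subgroup of $\R$. Let $\Lambda$ be the subgroup of its algebraic elements. It is also finitely generated, so its elements lie in one number field and have a common denominator. Consequently, only finitely many elements of $\Lambda$ have all their Galois conjugates bounded by a given constant.

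Consider a parabolic direction whose cylinders have circumferences $w_i$, heights $h_i$, moduli $m_i$ and areas $A_i$. The number $w_ih_j$ is the cross product of a core curve with a crossing saddle connection. So it lies in $\Lambda$ if it is algebraic.

By Lemma~\ref{L:TV}(2), the numbers $A_i/A_j=(m_i/m_j)(w_i/w_j)^2$ are algebraic and totally positive. Since $1/A_j=\sum_iA_i/A_j$, the number $A_j\in\Lambda$ has all its conjugates in $(0,1]$. It therefore lies in a finite set, and $A_j\ge A_*$ for some $A_*>0$ depending only on $x$.

Now let $\beta=w_ih_j$. Then $\beta^2=A_iA_jm_j/m_i$, so $\beta\in\Lambda$. As $m_j/m_i$ is rational, every conjugate $\beta'$ of $\beta$ satisfies
\[ |\beta'|^2\le m_j/m_i\le\beta^2/A_*^2. \]
So only finitely many values $\beta\le1$ occur, over all parabolic directions. Hence $w_ih_j\ge c_0$ for some $c_0\in(0,1]$. Any transverse saddle connection crosses one of the cylinders, and the lemma follows.
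\end{proof}

\begin{prop}\label{P:notrap}
For each $x\in\cH$ there are $H\ge1$ and $\eps_0\in(0,1/H]$ such that, for $\eps\le\eps_0$, no surface in $Gx\cap\cS_\eps$ is $(H\eps,\eps/2)$-trapped.
\end{prop}
\begin{proof}
Put $H=2L^2/c_0$ and $\eps_0=c_0/H$, with $L$ as in Theorem~\ref{T:L}. Suppose that $y\in Gx\cap\cS_\eps$ is trapped. By Lemma~\ref{L:parabolic}, the horizontal direction is parabolic, and so is the direction of every saddle connection with rise in $(0,H\eps)$. Cross products are $G$-invariant, so Lemma~\ref{L:galois} applies to $y$.

Some saddle connection has rise in $(0,\eps)$. Hence every horizontal circumference exceeds $c_0/\eps$. Let $e^t=L\eps/c_0$. On $g_ty$ every horizontal circumference exceeds $L$, so the cylinder provided by Theorem~\ref{T:L} is not horizontal. On $y$, its core has positive rise at most $Le^t<H\eps$. The same holds for its boundary saddle connections, so its direction is parabolic.

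The cross product of this core with a horizontal saddle connection of length at most $1$ is nonzero. It is smaller than $H\eps\le c_0$ in absolute value. This contradicts Lemma~\ref{L:galois}.
\end{proof}

\section{Returning to a compact set}\label{S:return}

\begin{prop}\label{P:return}
For each $\eps\le1$ there is a compact set $K\subset\cS_\eps$ such that every $y\in\cS_\eps$ has an $\eps$-path ending in the interior of $K$, relative to $\cS$. The costs of these paths can be taken to be bounded on each compact subset of $\cS_\eps$.
\end{prop}
\begin{proof}
The second assertion follows from the first, because paths persist. Since $\cS_\eps$ is locally compact and open in $\cS$, it suffices to find paths that end in a fixed compact subset of $\cS_\eps$.

Call a step \emph{minimal} if it is a shortest saddle connection in its direction. On the endpoint of a minimal step, the shortest horizontal saddle connection has length exactly $1$. For any $\delta\le1$, each surface in $\cS_\delta$ has a minimal $\delta$-step. Indeed, it has $\delta$-steps in infinitely many directions by Proposition~\ref{P:many}, while only finitely many saddle connections $(a,b)$ satisfy $|a|\le2$ and $|b|<\delta$.

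Put $\eps'=\eps^2/4$.

\step{Case 1: The surface $y$ is $(\eps,\eps')$-trapped.}
Take a minimal $\eps$-step. The endpoint is trapped, by ($*$). By Proposition~\ref{P:finite}, the trapped surfaces whose shortest horizontal saddle connection has length $1$ form finitely many $u_s$-orbits. These orbits are compact by Lemma~\ref{L:parabolic}, and they lie in $\cS_\eps$.

\step{Case 2: The surface $y$ is not $(\eps,\eps')$-trapped.}
By Lemma~\ref{L:turn}, a path leads to $\cS_{\eps'}$. Continue with two minimal $\eps'$-steps, with endpoints $y_1$ and $y_2=B_vy_1$.

We claim that $y_1$ and $y_2$ cannot both satisfy the second alternative of Corollary~\ref{C:fat}. Suppose that they do. Comparing areas, a horizontal cylinder $C_1$ of $y_1$ overlaps the preimage of a horizontal cylinder $C_2$ of $y_2$, where both have height at least $\eps/2$. The circumference $w$ of $C_2$ is at most $2/\eps$. On $y_1$ its core has holonomy $wv$, whose rise is positive and less than $2\eps'/\eps=\eps/2$. But a closed leaf of $C_2$ that enters $C_1$ must cross it, and so has rise at least $\eps/2$. This proves the claim.

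Thus, for $i=1$ or $i=2$, we have $u_sy_i\in K_*\cap\cS$ for arbitrarily large $s$. By Lemma~\ref{L:step}, one more step from $y_i$ ends in a compact subset of $\cS_\eps$ that depends only on $\eps$.
\end{proof}

\section{Few directions approach the trapped surfaces}\label{S:escape}

A surface on the orbit of $x$ may be extremely close to a trapped surface. The next proposition shows that a path can converge to trapped surfaces off the orbit in only countably many directions.

\begin{prop}\label{P:escape}
Fix $x\in\cH$ and $0<\eps'<\eps\le1$. There is a countable set $E\subset\R$ with the following property. Let $v_n=(a_n,b_n)\in\Hol(x)$ satisfy $a_n\to\infty$ and $b_n/a_n\to\alpha\notin E$. Suppose that
\begin{enumerate}
\item the surfaces $y_n=B_{v_n}x$ lie in a compact set,
\item the matrices $B_{v_{n+1}}B_{v_n}^{-1}$ are bounded, and
\item every limit point of $(y_n)$ is $(\eps,\eps')$-trapped.
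\end{enumerate}
Then some limit point of $(y_n)$ lies in $Gx$.
\end{prop}
\begin{proof}
Let $d$ be the rank of $H_1(x,\Sigma;\Z)$. A surface with an ordered basis of relative homology has a real $2\times d$ period matrix. Call its row space the \emph{period plane}. It is unchanged by the action of $G$. Write $x=(X,\omega)$, and let $P\subset H^1(X,\Sigma;\R)$ be the span of $\Re\omega$ and $\Im\omega$.

Let $\mathcal C$ be the set of planes in $H^1(X,\Sigma;\R)$ that agree, in some integral basis, with the period plane of a trapped surface in some integral basis. By Proposition~\ref{P:finite}, $\mathcal C$ is countable. Define
\[ E=\{\alpha:\ \Im\omega-\alpha\Re\omega\in Q\text{ for some }Q\in\mathcal C\text{ with }Q\ne P\}. \]
Two distinct planes share at most a line, so each $Q$ contributes at most one $\alpha$. Hence $E$ is countable.

By (1), we can triangulate each $y_n$ by saddle connections of length at most $R$, using triangles of area at least $1/R$, where $R$ is independent of $n$. Choose a homology basis among the edges. A saddle connection of length $\ell$ on $y_n$ then has coordinates $O(\ell+1)$ in this basis. Transporting the basis to $x$ gives an integral isomorphism $\phi_n:H^1(X,\Sigma;\R)\to\R^d$, and $\phi_n(P)$ is the period plane of $y_n$.

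\step{Step 1: There is $Q\in\mathcal C$ such that the planes $\phi_n(Q)$ range over a finite set and $\operatorname{dist}(\phi_n(P),\phi_n(Q))\to0$.}
Let $\mathcal P$ be the set of period planes of trapped surfaces, taken in bases of saddle connections of length at most $R$. By Proposition~\ref{P:finite}, each such basis comes from a basis of saddle connections of bounded length on one of finitely many surfaces. So $\mathcal P$ is finite.

Every subsequence of the triangulated surfaces $y_n$ has a convergent subsequence, and the limit is trapped. Hence there are $Q_n\in\mathcal P$ with $\operatorname{dist}(\phi_n(P),Q_n)\to0$.

By (2), the basis of $y_{n+1}$ has bounded length on $y_n$. So the integer matrices $M_n=\phi_{n+1}\phi_n^{-1}$ range over a finite set. It follows that $\operatorname{dist}(M_nQ_n,Q_{n+1})\to0$. Both planes range over finite sets, so they are equal for large $n$. Thus $Q=\phi_n^{-1}(Q_n)$ is eventually independent of $n$.

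\step{Step 2: $Q=P$.}
The vertical periods of $y_n$ are given by the class $\eta_n=a_n\Im\omega-b_n\Re\omega\in P$, and $\phi_n(\eta_n)$ is bounded. By Step 1 there are $\xi_n\in Q$ with $\phi_n(\eta_n-\xi_n)\to0$.

A fixed saddle connection $\sigma$ of $x$ has length $O(a_n)$ on $y_n$. Hence $(\eta_n-\xi_n)(\sigma)=o(a_n)$. Saddle connections span relative homology, so
\[ \xi_n/a_n\longrightarrow\Im\omega-\alpha\Re\omega. \]
This class therefore lies in $Q$. Since $\alpha\notin E$, we conclude that $Q=P$.

\step{Step 3: Some limit point lies in $Gx$.}
By Steps 1 and 2, the period planes of the $y_n$ range over a finite set. Pass to a subsequence along which this plane is constant and the triangulated surfaces, with their bases, converge to a surface $z$. The period matrices $\Pi_n$ of $y_n$ converge to the period matrix $\Pi$ of $z$, and they all have the same row space. So $\Pi_n=A_n\Pi$ with $A_n\to\mathrm{Id}$. The surfaces are glued from triangles in the same pattern, so $y_n=A_nz$. Both have area one, so $A_n\in G$ for large $n$.
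\end{proof}

\section{Proof of Theorems~\ref{T1} and~\ref{T2}}

Let $x\in\cH$ be a non-lattice surface. We fix constants in the following order, for $k\ge1$.
\begin{enumerate}
\item Let $H$ and $\eps_0$ be given by Proposition~\ref{P:notrap}, and put $\eps_k=2^{-k}\eps_0$.
\item Let $K_k\subset\cS_{\eps_k}$ be the compact set of Proposition~\ref{P:return}.
\item Let $C_k$ and $K_k'$ be given by Proposition~\ref{P:many} for $K_k$.
\item Choose $\kappa_k\ge1$ so that each surface in $K_k'$ has an $\eps_k$-path into $K_k$ of cost at most $\kappa_k$.
\item Choose $m_k$ with $\sum_{i=2}^{m_k}1/i\ge4C_k\kappa_k$, and put $M_k=C_km_k\kappa_k$.
\item Put $\delta_k=(\min_{K_k}\sys)/(2M_k)$.
\end{enumerate}

To bound Hausdorff measure from below, we take a countable family $\mathcal J$ of nondegenerate intervals with $\sum|J|^{1/2}<\infty$ and build a path whose limit avoids all of them. The bookkeeping resembles the potential game of Fishman--Simmons--Urba\'nski~\cite{FSU}. For $v=(a,b)\in\Hol(x)$ with $a>0$, define
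\[ \Phi(v)=a\sum_{J\in\mathcal J,\ J\cap I(v)\ne\emptyset}|J|^{1/2}. \]
The intervals along a path are nested. So a path of cost $\kappa$ multiplies $\Phi$ by at most $\kappa$.

\begin{lemma}\label{L:halve}
Suppose that $B_vx\in K_k$, and that each $J\in\mathcal J$ meeting $I(v)$ satisfies $|J|\le(C_km_ka)^{-2}$. Then there are two nonempty $\eps_k$-paths from $v$, of cost at most $M_k$, ending at vectors $v'$ and $v''$ such that
\[ B_{v'}x,\,B_{v''}x\in K_k,\qquad I(v')\cap I(v'')=\emptyset,\qquad\Phi(v'),\,\Phi(v'')\le\tfrac12\Phi(v). \]
The hypothesis on $\mathcal J$ holds whenever $\Phi(v)\le1/(C_km_k)$.
\end{lemma}
\begin{proof}
The last sentence is immediate from the definition of $\Phi$. Drop the index $k$. Take the first $m$ steps provided by Proposition~\ref{P:many}, and regard them as vectors $v^1,\dots,v^m\in\Hol(x)$. The first coordinate of $v^i$ is at most $Cia$. The intervals $I(v^i)\subset I(v)$ are disjoint and have length at least $2(Cma)^{-2}$. So each $J$ meets at most two of them, and
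\[ \sum_{i=1}^m\frac{\Phi(v^i)}{Ci}\le2\Phi(v). \]
If $\Phi(v^i)>\Phi(v)/(2\kappa)$ for all but at most one $i$, then the left side exceeds
\[ \frac{\Phi(v)}{2C\kappa}\sum_{i=2}^m\frac1i\ge2\Phi(v). \]
Hence two indices satisfy $\Phi(v^i)\le\Phi(v)/(2\kappa)$. Follow each of these two steps by a path into $K_k$ of cost at most $\kappa$.
\end{proof}

Call $v$ \emph{$k$-ready} if $B_vx\in K_k$ and $\Phi(v)\le1/(C_km_k)$.

\begin{lemma}\label{L:descend}
Let $v$ be $k$-ready, and let $\rho$ be a positive function tending to zero. There is an $H\eps_k$-path from $v$, through a vector $v'=(a',b')$, to a $(k+1)$-ready vector $v''=(a'',b'')$, with $a<a'\le a''$, such that the following holds. For every $\alpha\in I(v'')$ that is the limit of a continuation of this path,
\begin{enumerate}
\item $\sys(x_t^\alpha)\ge\delta_k$ for $\log a\le t\le\log a'$;
\item $\sys(x_t^\alpha)\ge\rho(t)$ for $\log a'\le t\le\log a''$.
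\end{enumerate}
Moreover, $\rho(t)\le\delta_{k+1}$ for all $t\ge\log a'$.
\end{lemma}
\begin{proof}
Iterating Lemma~\ref{L:halve} gives a binary tree of infinite $\eps_k$-paths from $v$, with distinct limits. Choose one whose limit lies outside the countable set that Proposition~\ref{P:escape} associates to the pair $(H\eps_k,\eps_{k+1})$. Let $v_n=(a_n,b_n)$ be the vector reached after $n$ applications of the lemma. Then
\[ B_{v_n}x\in K_k,\qquad a_{n+1}\le M_ka_n,\qquad\Phi(v_n)\to0. \]
By~\eqref{E:cocycle}, $B_{v_{n+1}}B_{v_n}^{-1}=B_w$, where $w$ has first coordinate in $[1,M_k]$ and slope in $[-1,1]$. So these matrices are bounded.

All limit points of $B_{v_n}x$ lie in $K_k\subset\cS_{\eps_k}$. If they were all $(H\eps_k,\eps_{k+1})$-trapped, then one of them would lie in $Gx$ by Proposition~\ref{P:escape}. This contradicts Proposition~\ref{P:notrap}. So some limit point $z$ is not trapped.

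By Lemma~\ref{L:turn} and Proposition~\ref{P:return}, an $H\eps_k$-path from $z$ ends in the interior of $K_{k+1}$. This path persists near $z$. Hence there is a constant $\kappa$ such that, for infinitely many $n$, an $H\eps_k$-path of cost at most $\kappa$ leads from $B_{v_n}x$ into $K_{k+1}$. Choose such an $n\ge1$ so large that $\kappa\Phi(v_n)\le1/(C_{k+1}m_{k+1})$ and
\[ \rho(t)\le\min\Big(\delta_{k+1},\ \frac{\min_{K_k}\sys}{2\kappa}\Big)\quad\text{for all }t\ge\log a_n. \]
Let $v'=v_n$, and let $v''$ be the end of the last path. Then $v''$ is $(k+1)$-ready. The bounds (1) and (2) follow from Lemma~\ref{L:limit}(3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
By Theorem~\ref{T:SW}, there are two vectors in $\Hol(x)$ whose cross product has absolute value in $(0,\eps_1)$. At least one of them is not vertical. After a change of sign, it is a vector $v$ with positive first coordinate and $B_vx\in\cS_{\eps_1}$. By Proposition~\ref{P:return}, we may replace it by a vector $v=(a,b)$ with $B_vx\in K_1$.

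Let $Y$ be the set of $\alpha\in I(v)$ such that $\sys(x_t^\alpha)\to0$ and $\sys(x_t^\alpha)\ge\rho(t)$ for all large $t$. Suppose that $Y$ has finite $\frac12$-dimensional Hausdorff measure. Then there is a constant $S$ such that $Y$ has covers $\mathcal J$ by arbitrarily short nondegenerate intervals with $\sum|J|^{1/2}\le S$.

Choose $n$ with $2^{-n}aS\le1/(C_1m_1)$. Then choose such a cover whose intervals are shorter than $(C_1m_1M_1^na)^{-2}$. We have $\Phi(v)\le aS$, and Lemma~\ref{L:halve} can be applied $n$ times in succession. This leads to a $1$-ready vector.

Now apply Lemma~\ref{L:descend} for $k=1,2,\dots$ in turn. We obtain an infinite path whose cross products tend to zero. Let $\alpha$ be its limit. Lemma~\ref{L:limit}(2) gives $\sys(x_t^\alpha)\to0$. Lemma~\ref{L:descend} gives $\sys(x_t^\alpha)\ge\rho(t)$ for all large $t$. So $\alpha\in Y$, and $\alpha$ belongs to some $J\in\mathcal J$. This interval meets the interval of every vector on the path, which forces $\Phi\to\infty$ along the path. But $\Phi\le1$ at each ready vector. This contradiction shows that $Y$ has infinite measure.

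Finally, let $r_\theta$ rotate the direction of slope $\alpha$ to the vertical. Then
\[ r_\theta=r_{\pi/2}\,p\begin{pmatrix}1&0\\-\alpha&1\end{pmatrix} \]
with $p$ upper triangular, so $g_tr_\theta x=r_{\pi/2}(g_{-t}pg_t)x_t^\alpha$. The matrices $g_{-t}pg_t$ are bounded for $t\ge0$. Thus $\sys(g_tr_\theta x)$ and $\sys(x_t^\alpha)$ agree up to a bounded factor. This factor, and the one arising from the cover in Section~\ref{S:horo}, are absorbed by running the argument with $\sqrt\rho$ in place of $\rho$. The map $\alpha\mapsto\theta$ is bi-Lipschitz on $I(v)$, so the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Suppose that the stabilizer $\Gamma$ of the surface is a lattice. A geodesic that diverges in the stratum also diverges in $G/\Gamma$. Its endpoint is then one of the countably many parabolic fixed points of $\Gamma$.

Otherwise, Theorem~\ref{T2} shows that $D(q)$ has Hausdorff dimension at least $\frac12$. It is contained in $DA(q)$, which has dimension at most $\frac12$ by~\cite{AAEKMU}.
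\end{proof}

\begin{proof}[Proof of Corollary~\ref{C1}]
By Cheung--Eskin~\cite[Theorem 1.1]{CE}, there is $\gamma>0$ such that the vertical foliation of $y$ is uniquely ergodic whenever $\sys(g_ty)\ge t^{-\gamma}$ for all large $t$. Apply Theorem~\ref{T2} with $\rho(t)=1/\log(t+2)$ to the cover described in Section~\ref{S:horo}. Unique ergodicity descends from the cover. The upper bound comes from Theorem~\ref{T1}.
\end{proof}

\end{document}
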